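\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\M{\mathbb{M}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cY{\mathcal{Y}}
\def\Ainf{A_{\mathrm{inf}}}
\def\BdR{B_{\mathrm{dR}}^+}
\def\Fil{\mathrm{Fil}}
\def\gr{\mathrm{gr}}
\def\GL{\mathrm{GL}}
\def\Spa{\mathrm{Spa}}
\def\Aut{\mathrm{Aut}}
\def\len{\mathrm{length}\,}
\def\un{\mathrm{un}}
\def\kb{\overline{\kappa}}
\def\wh{\widehat}
\def\ra{\rightarrow}

\begin{document}

\title{Period domains at deep level and divisibility of Griffiths heights}
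\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth projective family over a $d$-dimensional base, and a cohomology group of the fibers of Hodge level $h$. We prove that if its monodromy is trivial modulo $p^n$, with $n\geq 4h+4$, then the top self-intersection of the Griffiths line bundle is divisible by $p^{d(n-4h)}$. The loss $4h$ is independent of the family, the base, the rank and the prime. The same holds for all de Rham $p$-adic local systems. As a corollary, we get a congruence for Chern numbers of algebraic fibrations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Scholze \cite{Sch3} showed that a Shimura variety of Hodge type becomes perfectoid when its level at $p$ is made infinite. Shen \cite{Sh} extended this to abelian type, deduced it for moduli of polarized K3 surfaces, and pointed to moduli of Calabi--Yau varieties as a further target. Hansen and Johansson \cite{HJ} treated pre-abelian type. For arbitrary Shimura data, He \cite{He} proved a pointwise version, and Nath \cite{Nat} and, in the proper case, Partofard \cite{Pa} proved the global one for large $p$.

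All these results concern a tower over one fixed algebraic variety. Most families of varieties do not map to a Shimura variety. Their periods lie in a quotient $\Gamma\backslash\mathcal{D}$ of a non-classical period domain, which is not algebraic \cite{GRT} and has no known $p$-adic model. One can still ask what remains of the theorems above. Any answer has to be a statement about all families at once, with constants that do not depend on the family.

On the special fiber of a perfectoid space Frobenius is invertible, so every line bundle is infinitely $p$-divisible. We show that a quantitative form of this property survives for every period domain, along all horizontal subvarieties of geometric origin. It concerns the line bundle that Griffiths \cite{Gr} showed to be positive in horizontal directions. Over a curve its degree is the function field analogue of Kato's height of a motive \cite{Ka}, and for abelian varieties it is the Faltings height.

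There is earlier work on the constraints that a full level structure puts on a family. Nadel \cite{Nad}, Hwang--To \cite{HT} and Brunebarbe \cite{Br} obtain inequalities and hyperbolicity by complex geometry. Litt \cite{Li} shows that a semisimple arithmetic local system on a fixed variety is trivial if it is trivial modulo a high power of $p$. The constraint found here is of a different kind: it is a congruence.

\subsection{Main results and the strategy}
Let $X$ be a smooth projective variety of dimension $d$, let $Z\subset X$ be a simple normal crossings divisor, possibly empty, and put $U=X\setminus Z$. Let $D$ be a vector bundle on $X$ filtered by subbundles. Its \emph{Griffiths line bundle} is
\[\lambda=\bigotimes_i(\det\gr^iD)^{\otimes i}.\]
We say that $D$ has \emph{Hodge level at most $h$} if the indices $i$ with $\gr^iD\neq0$ lie in an interval $[a,a+h]$.

\begin{theorem}\label{T:geometric}
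Let $X$ be defined over $\C$, let $f:\cY\ra U$ be smooth and projective with fiber $Y$, and let $w\geq 0$. Assume that $H^w(Y)$ has Hodge level at most $h$, and that $\pi_1(U)$ acts trivially modulo $p^n$ on $H^w(Y,\Z)/\mathrm{torsion}$, where $n\geq4h+4$. Let $D$ be the canonical extension to $X$ of the $w$-th relative de Rham cohomology, with its Hodge filtration. Then
\[p^{d(n-4h)}\ \text{ divides }\ (\lambda^d).\]
\end{theorem}

The local monodromy is automatically unipotent here. We deduce the theorem from a $p$-adic one, in which no family is needed.

\begin{theorem}\label{T:main}
Let $X$ be defined over a finite extension $K$ of $\Q_p$. Let $\T$ be a torsion-free $\Z_p$-local system on $U$ which is de Rham and has unipotent geometric monodromy along $Z$. Let $D$ be the associated filtered logarithmic connection on $X$, of Hodge level at most $h$. If $\T/p^n$ is constant on $U_{\overline K}$ and $n\geq 4h+4$, then $p^{d(n-4h)}$ divides $(\lambda^d)$.
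\end{theorem}

For an arbitrary fibration we get the following consequence.

\begin{corollary}\label{C:chern}
Let $\cY\ra X$ be a smooth projective morphism onto a smooth projective complex curve, with connected fiber $Y$ of dimension $e\geq1$. If the monodromy on $H^*(Y,\Z)/\mathrm{torsion}$ is trivial modulo $p^n$ and $n\geq4e+4$, then
\[c_1c_e(\cY)\equiv c_1c_e(X\times Y)\pmod{12\,p^{\,n-4e}}.\]
\end{corollary}

These statements are not topological. A weight two period domain with $h^{2,0}\geq2$ contains non-horizontal rational curves on which $\lambda$ has nonzero degree, and these map to $\Gamma\backslash\mathcal{D}$ for every $\Gamma$. So the class of $\lambda$ on $\Gamma\backslash\mathcal{D}$ does not become divisible as $\Gamma$ shrinks, even when tested against holomorphic curves. See also subsection \ref{S:remarks}.

We now describe the proof. A de Rham local system defines a $\BdR$-lattice $\Xi\subset\T\otimes\BdR$. The Hodge--Tate period map remembers only the flag induced by $\Xi$. For minuscule weights, as on a Shimura variety, the flag determines $\Xi$. In general the flag can vary quickly while $\Xi$ barely moves, and we therefore work with the whole lattice. At a generic point of the special fiber of a model of $X$, with residue field $\kappa$, it specializes to a point $\Lambda$ of the Witt vector affine Grassmannian of \cite{Zh,BS}. There are three steps.
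\begin{enumerate}
\item The number $(\lambda^d)$ is a sum, over the components of a special fiber, of degrees of the determinant bundle of Bhatt and Scholze at $\Lambda$.
\item The lattice $\Lambda$ is generated by vectors with entries in $W(\kappa^{p^{n-3h}})$. This is Theorem \ref{T:local}, the heart of the paper. The connection on $D$ forces $\Xi$ to be horizontal modulo $p^{n-3h}$ for the \emph{trivial} connection in a basis close to one of $\T$.
\item The determinant of such a lattice is a $p^{n-4h+1}$-th power.
\end{enumerate}
Step (2) uses the Tate--Sen method, cf.\ \cite{BC,Fa}, in the $q$-de Rham coordinates of \cite{BMS}. The principle that level structure at $p$ kills derivatives modulo $p$ underlies the work of Farb, Kisin and Wolfson \cite{FKW} on essential dimension, and its infinitesimal form is geometric Sen theory \cite{RC}.

The results fall short of what one would like in three ways. For $h\geq3$ we control only $\lambda$, and not the individual Hodge bundles. We cannot treat integral variations of Hodge structure that are not known to come from de Rham local systems. Finally, we obtain nothing for small $n$, and the constant $4h$ is surely not optimal.

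\subsection{Overview of the paper}
Section 2 carries out step (3) and section 3 carries out step (2). In section 4 we do step (1) and prove Theorem \ref{T:main}. Section 5 treats complex families. Throughout, $C=\C_p$, its residue field is $k$, and $r$ is the rank of the local system.

\section{Some preliminaries on lattices over Witt vectors}

\subsection{A brief review of the determinant}
Let $R$ be a perfect $\mathbb{F}_p$-algebra. A \emph{chain} over $R$ is a sequence of free $W(R)$-modules
\[W(R)^r=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_h\]
such that each $\Lambda_{i-1}/\Lambda_i$ is a finite free $R$-module. Chains are preserved by base change along maps of perfect rings.

\begin{theorem}[{\cite[Theorem 5.7]{BS}}]\label{T:BS}
To each perfect complex $Q$ of $W(R)$-modules with $Q[1/p]=0$ one can attach an invertible $R$-module $\det Q$. It is functorial for isomorphisms, compatible with base change and multiplicative in exact triangles. On finite projective $R$-modules it is the usual determinant.
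\end{theorem}

Thus for a chain, $\bigotimes_i\det(\Lambda_{i-1}/\Lambda_i)=\det(\Lambda_0/\Lambda_h)$ depends only on $\Lambda_h$.

\begin{lemma}\label{L:saturated}
For a chain over a perfect valuation ring $V$ with fraction field $V'$, we have $\Lambda_h=W(V)^r\cap(\Lambda_h\otimes_{W(V)} W(V'))$.
\end{lemma}
\begin{proof}
Each $\Lambda_{i-1}/\Lambda_i$ injects into its base change to $V'$. Hence so does $\Lambda_0/\Lambda_h$.
\end{proof}

\subsection{Lattices defined over subfields of $p$-th powers}
Let $Y$ be an integral projective $k$-variety with function field $\kappa$. By a \emph{valuation ring of $\kb$} we mean one that contains $k$ and has fraction field $\kb$.

\begin{proposition}\label{P:det}
Let $m\geq h\geq1$. Let $\Lambda\subset W(\kb)^r$ be a submodule which contains $p^hW(\kb)^r$ and is generated by vectors in $W(\kappa^{p^m})^r$. Then there are a normal projective variety $Y'$ with a birational morphism to $Y$, a line bundle $\cN$ on $Y'$, and an $\Aut(\kb/\kappa)$-equivariant isomorphism
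\[\cN^{\otimes p^{m-h+1}}\otimes\kb\simeq\det\big(W(\kb)^r/\Lambda\big).\]
For every valuation ring $V$ of $\kb$, it identifies $\cN^{\otimes p^{m-h+1}}\otimes V$ with $\det\big(W(V)^r/(\Lambda\cap W(V)^r)\big)$.
\end{proposition}
\begin{proof}
Put $\Lambda_i=\Lambda+p^iW(\kb)^r$. For $1\leq i\leq h+1$, let $\kappa_i\subset\kappa$ and $\cO_i\subset\cO_{Y'}$ be the subrings of $p^{m-i+1}$-th powers. We use the formula
\[p^{-1}(0,x_1,x_2,\dots)=(x_1^{1/p},x_2^{1/p},\dots).\]
It shows that division by $p$, when possible, takes $W(\kappa_i)$ into $W(\kappa_{i+1})$ and $W(\cO_i)$ into $W(\cO_{i+1})$.

Start with $Y'$ the normalization of $Y$. Modifying $Y'$ along the way, we construct by induction, locally on $Y'$, matrices $B_{i-1}$ whose columns form a basis of $\Lambda_{i-1}$, such that:
\begin{enumerate}
\item[(a)] two of these local bases differ by an element of $\GL_r(W(\cO_i))$;
\item[(b)] every vector of $\Lambda_{i-1}\cap W(\kappa_1)^r$ has coordinates in $W(\kappa_i)$ in the basis $B_{i-1}$.
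\end{enumerate}
Take $B_0=1$, and suppose that $B_{i-1}$ is given. By (a), $\Lambda_{i-1}/p\Lambda_{i-1}$ comes from a vector bundle $\mathcal{E}_i$ over $\cO_i$. The module $\Lambda_i$ is generated by vectors in $W(\kappa_1)^r$, so by (b) the subspace $\Lambda_i/p\Lambda_{i-1}$ is defined over $\kappa_i$. The scheme $(Y',\cO_i)$ is isomorphic to $Y'$ by a power of Frobenius. So after a normalized blow-up of $Y'$, this subspace extends to a subbundle $\mathcal{F}_i\subset\mathcal{E}_i$.

Locally, choose $g\in\GL_r(W(\cO_i))$ whose last columns reduce to a basis of $\mathcal{F}_i$. Put $B_i=B_{i-1}g\delta$, where $\delta=\mathrm{diag}(p,\dots,p,1,\dots,1)$ has $\mathrm{rank}(\mathcal{F}_i)$ entries equal to $1$. Applying $\delta^{-1}$ involves one division by $p$, so (a) and (b) hold for $B_i$.

The $B_i$ define chains locally on the perfection of $Y'$, whose successive quotients are the pullbacks of the $\mathcal{E}_i/\mathcal{F}_i$. The line bundle $\bigotimes_{i=1}^h\det(\mathcal{E}_i/\mathcal{F}_i)$ has transition functions in $\cO_h$. On $Y'$ it is therefore of the form $\cN^{\otimes p^{m-h+1}}$. Every $V$ has a center on $Y'$, so the assertions follow from Theorem \ref{T:BS} and Lemma \ref{L:saturated}.
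\end{proof}

\section{De Rham lattices at deep level}

\subsection{The local theorem}\label{S:local}
Let $\kappa$ be a finitely generated extension of $k$ of transcendence degree $d$. Let $\cO$ be a complete discrete valuation ring over $W(k)$ with uniformizer $p$ and residue field $\kappa$. Choose $u_1,\dots,u_d\in\cO$ lifting a separating transcendence basis, so that $\cO$ is $p$-adically formally \'etale over $W(k)[u_1,\dots,u_d]$. Let $H$ be the complete valued field with ring of integers
\[\cO_H=\cO\,\wh\otimes_{W(k)}\cO_C.\]
Let $F$ be its completed algebraic closure, with residue field $\kb$, and let $G$ be the absolute Galois group of $H$.

Fix $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in\cO_C^\flat$ and put
\[\mu=[\epsilon]-1,\qquad\tau=[\epsilon^{1/p}]-1,\qquad\xi=\mu/\tau.\]
Then $\xi$ generates the kernel of $\Ainf(\cO_F)\ra\cO_F$, and the reduction map $\Ainf(\cO_F)\ra W(\kb)$ sends $\xi$ to $p$. The group $G$ fixes $\mu$, $\tau$ and $\xi$.

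\begin{theorem}\label{T:local}
Let $h\geq1$ and $n\geq4h+4$. Let $G$ act continuously on $T=\Z_p^r$, trivially modulo $p^n$. Put $\M=T\otimes\BdR(F)$. Let $\Xi$ be a $G$-stable submodule with
\[\xi^h\M\subset\Xi\subset\M,\]
such that the $F$-vector space $\Xi/\xi\Xi$ has a $G$-invariant basis. Let $\Lambda\subset W(\kb)^r$ be the submodule generated by the image of $\Xi\cap(T\otimes\Ainf(\cO_F))$. Then $\Lambda$ is generated by vectors in $W(\kappa^{p^{n-3h}})^r$.
\end{theorem}

Note that $\Lambda$ contains $p^hW(\kb)^r$. The proof occupies the rest of this section.

\subsection{Toric coordinates}
Let $H_\infty$ be the completion of $H(u_1^{1/p^\infty},\dots,u_d^{1/p^\infty})$. It is a perfectoid field. Let $G_\infty\subset G$ be the subgroup fixing it, and let $\gamma_1,\dots,\gamma_d$ be the generators of $\Gamma=G/G_\infty\simeq\Z_p^d$ given by $\epsilon$. For $j\geq1$ put
\[S_j=\Ainf(\cO_C)/\xi^j,\qquad A_j=\cO\,\wh\otimes_{W(k)}S_j,\qquad R_j=\Ainf(\cO_F)/\xi^j.\]
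These rings are $p$-adically complete and $p$-torsion free. Since $\xi\equiv p$ modulo $\tau$,
\begin{equation}\label{E:tau}
\tau\ \text{ divides }\ p^j\ \text{ in }S_j.
\end{equation}

By formal \'etaleness, $u_i\mapsto[u_i^\flat]$ defines a map $A_j\ra\Ainf(\cO_{H_\infty})/\xi^j$ lifting the inclusion of $\cO_H$. As in \cite[\S9]{BMS}, one checks modulo $\xi$ that
\begin{equation}\label{E:decomp}
R_j^{G_\infty}=\Ainf(\cO_{H_\infty})/\xi^j=\wh{\bigoplus_\alpha}\,A_j[u^\flat]^\alpha,\qquad\alpha\in(\Z[1/p]\cap[0,1))^d.
\end{equation}
The first equality follows by induction on $j$ from the Ax--Sen--Tate theorem. We call the sum of the terms with $\alpha\neq0$ the \emph{nonintegral part}.

The element $\gamma_i$ preserves $A_j$, is $S_j$-linear, and sends $u_i$ to $[\epsilon]u_i$. On the $(p,\xi)$-adic completion of $\cO\otimes_{W(k)}\Ainf(\cO_C)$ it is the identity modulo the nonzerodivisor $\mu$. So we can write
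\[\gamma_i=1+\mu\nabla_i\quad\text{on }A_j,\]
with $S_j$-linear operators $\nabla_i$ compatible as $j$ varies. Let $\partial_i$ be the continuous $S_j$-linear derivation $u_i\,\partial/\partial u_i$ of $A_j$.

\begin{lemma}\label{L:estimates}
\begin{enumerate}
\item If $\alpha_i\neq0$, then $\gamma_i-1$ is injective on $A_j[u^\flat]^\alpha$, and its image contains $p^jA_j[u^\flat]^\alpha$.
\item If $G'\subset G_\infty$ is open and normal, there is $\beta\in R_j^{G'}$ with $\sum_{g\in G_\infty/G'}g(\beta)=p^j$.
\item On $A_h$, the operator $p^{h-1}\partial_i$ is a polynomial in $\nabla_i$ with coefficients in $S_h$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On this summand $\gamma_i-1$ acts as $([\epsilon]^{\alpha_i}-1)+[\epsilon]^{\alpha_i}\mu\nabla_i$. The element $[\epsilon]^{\alpha_i}-1$ divides $\tau$. So the operator is $[\epsilon]^{\alpha_i}-1$ times a unipotent one, and \eqref{E:tau} applies.

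(2) By almost purity for the perfectoid field $H_\infty$, the element $p$ is the trace of an integer $b$ of $F^{G'}$. Lift $b$ to $\Ainf(\cO_{F^{G'}})/\xi^j$. The trace of the lift is $p+\nu$, where $\nu$ is $G_\infty$-invariant and $\nu^j=0$. This divides $p^j$ in $R_j^{G_\infty}$.

(3) On $A_j[1/p]$ we have $\gamma_i=\exp(\log(1+\mu)\partial_i)$. Indeed, both sides are continuous $S_j$-algebra automorphisms lifting the identity of $H$, and they agree on the coordinates. Take $j=h+1$ and divide by $\mu$. On $A_h[1/p]$ we get
\[\partial_i=\frac{\log(1+\mu\nabla_i)/\mu}{\log(1+\mu)/\mu}.\]
Numerator and denominator lie in $\Z_p[\nabla_i][[\mu/p]]$, because $v_p(l)\leq l-1$ for $l\geq1$. The denominator has constant term $1$, and $\mu^h=0$ in $S_h$.
\end{proof}

\subsection{Descent}
From now on $j=h+1$, so that $n>3j$. The next lemma is the usual Tate--Sen argument. We give the proof because we need its constants.

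\begin{lemma}\label{L:sen}
There is $P\in1+p^{n-2j}M_r(R_j)$ whose columns, as elements of $T\otimes R_j$, are fixed by $G_\infty$, and on which $\gamma_i$ acts by a matrix $U_i\in1+p^{n-j}M_r(A_j)$.
\end{lemma}
\begin{proof}
Let $(U_g)$ be the cocycle giving the action in some basis. A change of basis $P$ replaces it by $P^{-1}U_g\,g(P)$.

Suppose that $U_g\equiv1$ modulo $p^a$ for $g\in G_\infty$, with $a\geq n$. Choose $G'$ on which $U_g\equiv1$ modulo $p^{a+j+1}$, and take $\beta$ as in Lemma \ref{L:estimates} (2). Put $P=p^{-j}\sum g(\beta)U_g$, summed over representatives of $G_\infty/G'$. Then $P\equiv1$ modulo $p^{a-j}$, and $U_g\,g(P)\equiv P$ modulo $p^{a+1}$ for $g\in G_\infty$. Iterate, starting from $a=n$. We obtain a change of basis congruent to $1$ modulo $p^{n-j}$, after which the cocycle is trivial on $G_\infty$.

Now put $a=n-j$, so $a>2j$. The matrices $U_i=U_{\gamma_i}$ have entries in \eqref{E:decomp} and are congruent to $1$ modulo $p^a$. Suppose that their nonintegral parts $U_i'$ vanish modulo $p^b$, with $b\geq a$. The relation $U_i\gamma_i(U_l)=U_l\gamma_l(U_i)$ gives
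\[(\gamma_i-1)U_l'\equiv(\gamma_l-1)U_i'\pmod{p^{a+b}}.\]
For each $\alpha\neq0$ choose $i$ with $\alpha_i\neq0$, and let $X_\alpha$ be $(1-\gamma_i)^{-1}$ of the $\alpha$-component of $U_i'$. By Lemma \ref{L:estimates} (1), the sum $X=\sum X_\alpha$ converges and vanishes modulo $p^{b-j}$. By the same lemma, $(1-\gamma_l)X\equiv U_l'$ modulo $p^{a+b-j}$ for every $l$. Both $a+b-j$ and $2b-2j$ exceed $b$, so
\[(1+X)^{-1}U_l\,\gamma_l(1+X)\equiv U_l-U_l'\pmod{p^{b+1}}.\]
Iterating from $b=a$ removes the nonintegral parts, by a change of basis congruent to $1$ modulo $p^{a-j}$.
\end{proof}

Let $E=P\cdot A_j^r\subset T\otimes R_j$. We identify $E$ with $A_j^r$, on which $\gamma_i$ then acts as $U_i\gamma_i$. Put $\mathcal{W}=\M/\xi^j\M$, so that $\mathcal{W}=E[1/p]\otimes_{A_j}R_j$.

The rings $A_j[1/p]$ and $R_j[1/p]$ are Artinian local of length $j$, with maximal ideal generated by $\xi$. Base change from the first to the second is therefore faithfully flat and preserves lengths.

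\begin{lemma}\label{L:descent}
Let $N=\Xi/\xi^j\M\subset \mathcal{W}$ and $N_0=N\cap E[1/p]$. Then $N=N_0\otimes_{A_j}R_j$, and $(U_i\gamma_i-1)N_0\subset\xi N_0$ for all $i$.
\end{lemma}
\begin{proof}
Call a semilinear $G$-module \emph{unipotent} if it is a finite successive extension of copies of $F$. This property passes to subquotients. By hypothesis $\xi^{-h}\Xi/\xi^j\Xi$ is unipotent, and hence so is its subquotient $\mathcal{W}$.

For a subquotient $\mathcal{W}'$ of $\mathcal{W}$, let $(\mathcal{W}')^\un$ be the set of vectors fixed by $G_\infty$ and killed by a power of each $\gamma_i-1$. This is a left exact functor to $A_j[1/p]$-modules. By \eqref{E:decomp} and Lemma \ref{L:estimates} (1) we have $F^\un=H$. Therefore $\len(\mathcal{W}')^\un\leq\len \mathcal{W}'$.

We claim that $\mathcal{W}^\un=E[1/p]$. Since $U_i\equiv1$ modulo $p^{j+1}$, the operator $U_i\gamma_i-1$ is injective on $E[u^\flat]^\alpha$ when $\alpha_i\neq0$. This gives $\mathcal{W}^\un\subset E[1/p]$. The same argument modulo $\xi$ shows that $(\mathcal{W}/\xi \mathcal{W})^G$ lies in the $H$-vector space $\overline E=E[1/p]/\xi$.

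For the other inclusion, it suffices to show that the commuting linear operators $\gamma_i$ on $\overline E$ are unipotent. If not, $\overline E$ has a nonzero $\Gamma$-stable summand $\overline E'$ on which some $\gamma_i-1$ is invertible. The module $\overline E'\otimes_HF$ is unipotent, so it has a nonzero invariant vector. This vector lies in $\overline E$, hence in $\overline E'$, which is absurd. The claim follows.

For any stable submodule $N'\subset \mathcal{W}$ we now have
\[\len \mathcal{W}=\len \mathcal{W}^\un\leq\len (N')^\un+\len(\mathcal{W}/N')^\un\leq\len \mathcal{W}.\]
So $(N')^\un=N'\cap E[1/p]$ has the same length as $N'$, and it generates $N'$. Applied to $N$ and $\xi N$, this gives the first assertion and $(\xi N)^\un=\xi N_0$. Finally, $N/\xi N=\Xi/\xi\Xi$ is isomorphic to $F^r$, so $\Gamma$ acts trivially on $(N/\xi N)^\un=H^r$. This gives the second assertion.
\end{proof}

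\subsection{Horizontality}
The module $N_0$ contains $\xi^hE[1/p]$. Define
\[L=A_h^r\cap\big(N_0/\xi^hE[1/p]\big),\qquad Q=A_h^r/L,\qquad m=n-3h.\]
The module $Q$ is $p$-torsion free, and $m\geq h$.

\begin{lemma}\label{L:horizontal}
We have $\partial_iL\subset L+p^mA_h^r$ for all $i$.
\end{lemma}
\begin{proof}
Let $x\in L$, and lift it to $\tilde x\in A_j^r\cap N_0$. We have
\[(U_i\gamma_i-1)\tilde x=\xi\tau\nabla_i\tilde x+p^{n-j}y\qquad\text{for some }y\in A_j^r.\]
By Lemma \ref{L:descent} the left side lies in $\xi N_0$. Since $A_j/\xi$ is $p$-torsion free, $y$ is divisible by $\xi$. Multiplication by $\xi$ is injective from $A_h[1/p]$ to $A_j[1/p]$, so we can divide by $\xi$ and obtain
\[\tau\nabla_ix\in L+p^{n-j}A_h^r.\]
By \eqref{E:tau}, the same holds for $p^h\nabla_ix$. As $Q$ is $p$-torsion free, $\nabla_ix$ lies in $L'=L+p^{n-2h-1}A_h^r$. Thus $L'$ is stable under $\nabla_i$, and by Lemma \ref{L:estimates} (3) it is stable under $p^{h-1}\partial_i$. Using once more that $Q$ is $p$-torsion free, we find $\partial_ix\in L+p^{n-3h}A_h^r$.
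\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
\emph{Step 1: the image of $L$ in $W_h(\kb)^r$ generates $\Lambda/p^hW(\kb)^r$.}
Filter $Q$ by the submodules $Q\cap\xi^iQ[1/p]$. The graded pieces are torsion-free $\cO_H$-modules, and they stay torsion free after tensoring with $\cO_F$. The filtration stays exact after tensoring with $R_h[1/p]$. By d\'evissage, $Q\otimes_{A_h}R_h$ is $p$-torsion free.

By Lemma \ref{L:descent}, $(Q\otimes_{A_h}R_h)[1/p]=\M/\Xi$. Hence $P\cdot L$ generates the kernel of $T\otimes R_h\ra\M/\Xi$. As $n-2j\geq h$, the matrix $P$ maps to the identity over $W_h(\kb)$. This proves Step 1.

\emph{Step 2: $L$ has horizontal generators modulo $p^m$.}
The $W_m(k)$-module $(S_h/p^m)^r$ is flat, hence free. A basis $(b_\iota)_{\iota\in I}$ of it is a basis of $(A_h/p^m)^r$ over $\cO/p^m$, killed by all $\partial_i$. Choose $J\subset I$ such that $(b_\iota)_{\iota\in J}$ maps to a $\kappa$-basis of $Q/p$. Since $Q$ is $p$-torsion free, it maps to a basis of $Q/p^m$ over $\cO/p^m$. So the image of $L$ in $(A_h/p^m)^r$ has a basis of the form
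\[b_\iota-\sum_{\iota'\in J}c_{\iota\iota'}b_{\iota'},\qquad\iota\in I\setminus J,\quad c_{\iota\iota'}\in\cO/p^m,\]
the sums being finite. By Lemma \ref{L:horizontal}, $\sum_{\iota'}\partial_i(c_{\iota\iota'})b_{\iota'}$ also lies in this image. Therefore $\partial_ic_{\iota\iota'}=0$ for all $i$.

\emph{Step 3: horizontal elements are $p^m$-th powers.}
The $b_\iota$ map into $W_h(k)^r$. It remains to show that an element $c\in\cO/p^m$ killed by all $\partial_i$ maps into $W_h(\kappa^{p^m})$. This computation is classical; we recall it.

Let $\varphi$ be the Frobenius lift on $\cO$ with $\varphi(u_i)=u_i^p$. The map $\cO\ra W_h(\kb)$ sends $u_i$ to the Teichm\"uller lift $[\bar u_i]$. By formal \'etaleness it lands in $W_h(\kappa)$ and commutes with Frobenius. So $\varphi^m(\cO)$ maps into $W_h(\kappa^{p^m})$. Write
\[c=\sum_{0\leq\alpha_i<p^m}\varphi^m(c_\alpha)u^\alpha.\]
Modulo $p^m$, the derivation $\partial_i$ multiplies the term of index $\alpha$ by $\alpha_i$. Hence for $\alpha\neq0$, the coefficient $c_\alpha$ is divisible by $p^{m-v}$, where $v=\min_iv_p(\alpha_i)$. The only nonzero Witt component of $p^{m-v}[\bar u^\alpha]$ is $\bar u^{\alpha p^{m-v}}$, which lies in $\kappa^{p^m}$. This finishes the proof.
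\end{proof}

\section{The Griffiths line bundle at deep level}

We now prove Theorem \ref{T:main}. The bundle $\det D$ has a logarithmic connection with zero residues, so it is numerically trivial. After a Tate twist we may therefore assume that $\Fil^0D=D$ and $\Fil^{h+1}D=0$. Then
\[\lambda=\bigotimes_{i=1}^h\det\Fil^iD,\]
and we may assume that $h\geq1$. We write $X_C$ for the adic space over $C$, with the logarithmic structure given by $Z$.

\subsection{The de Rham lattice}
The sheaf $\T$ extends to a local system on the pro-Kummer \'etale site of $X_C$. On this site we have the sheaves $\wh\cO^+\subset\wh\cO$, $\mathbb{A}_{\mathrm{inf}}$ and $\mathbb{B}_{\mathrm{dR}}^+$. Put $\M=\T\otimes\mathbb{B}_{\mathrm{dR}}^+$. We use the following form of the $p$-adic Riemann--Hilbert correspondence. It is \cite[Theorem 7.6, Proposition 7.9]{Sch2} when $Z$ is empty; for the general case see \cite[\S\S2.3, 3.2]{DLLZ}.

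\begin{theorem}\label{T:RH}
There is a $\mathbb{B}_{\mathrm{dR}}^+$-submodule $\Xi\subset\M$ with an isomorphism $\Xi/\xi\Xi\simeq D\otimes\wh\cO$, with the following property. Locally, $\Xi$ has a basis $e_1,\dots,e_r$ and there are integers $a_l\in[0,h]$ such that the $\xi^{-a_l}e_l$ form a basis of $\M$, and the $e_l$ with $a_l\geq a$ reduce to a basis of $\Fil^aD\otimes\wh\cO$.
\end{theorem}

Explicitly, $\Xi$ is the sheaf of horizontal sections of $D\otimes\cO\mathbb{B}^+_{\mathrm{dR},\log}$. The period sheaf is locally a power series ring over $\mathbb{B}^+_{\mathrm{dR}}$. One gets the $e_l$ by setting the variables equal to zero in the filtered comparison isomorphism between $\T$ and $D$.

Put $\Xi_i=\Xi+\xi^i\M$ for $0\leq i\leq h$. The quotient $\Xi_{i-1}/\Xi_i$ is a locally free $\wh\cO$-module, with basis the $\xi^{i-1-a_l}e_l$ for $a_l\geq i$. The images of the sheaves $\xi^{i-1}\M\cap\xi^{i-1-a}\Xi$ filter it, with graded pieces $\gr^aD\otimes\wh\cO$ for $a\geq i$. Hence
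\begin{equation}\label{E:lambda}
\bigotimes_{i=1}^h\det(\Xi_{i-1}/\Xi_i)\simeq\lambda\otimes\wh\cO.
\end{equation}

\subsection{An integral structure}
Define $M_0=\T\otimes\mathbb{A}_{\mathrm{inf}}$, $M_i=M_0\cap\Xi_i$ and $Q_i=M_{i-1}/M_i$.

\begin{lemma}\label{L:integral}
Each $M_i$ is locally free over $\mathbb{A}_{\mathrm{inf}}$, and $M_i\otimes\mathbb{B}^+_{\mathrm{dR}}=\Xi_i$. Each $Q_i$ is locally free over $\wh\cO^+$, and $Q_i[1/p]=\Xi_{i-1}/\Xi_i$.
\end{lemma}
\begin{proof}
By induction, let $f_1,\dots,f_r$ be a local basis of $M_{i-1}$. Its image generates the vector bundle $\Xi_{i-1}/\Xi_i$. Work on the open subset where a given maximal minor of this image, say the one formed by the $f_l$ with $l\in I$, has the largest absolute value. There these $f_l$ form a basis of $Q_i$. The other $f_{l'}$ are combinations of them with coefficients $c_{l'l}\in\wh\cO^+$. Lift these coefficients to $\tilde c_{l'l}\in\mathbb{A}_{\mathrm{inf}}$. Then the $\xi f_l$ and the $f_{l'}-\sum_l\tilde c_{l'l}f_l$ form a basis of $M_i$, and also of $\Xi_i$.
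\end{proof}

By \eqref{E:lambda}, $\lambda^+=\bigotimes_i\det Q_i$ is an invertible $\wh\cO^+$-submodule of $\lambda\otimes\wh\cO$.

\begin{lemma}\label{L:model}
There are an integer $e\geq1$, a projective flat formal model $\mathfrak{X}$ of $X_C$ with reduced special fiber, and a line bundle $\cL$ on $\mathfrak{X}$ extending $\lambda^{\otimes e}$, such that $\cL\otimes\wh\cO^+=(\lambda^+)^{\otimes e}$.
\end{lemma}
\begin{proof}
Let $x\in X_C$, and let $s$ generate $\lambda$ near $x$. By approximation, there is a Kummer \'etale neighborhood $(X',x')$ of $x$ over which $\lambda^+$ is generated by $fs$, with $f\in\cO(X')^\times$. The value group at $x$ has finite index in the one at $x'$. So there are $e_x\geq1$ and a unit $g$ near $x$ with $|f(x')|^{e_x}=|g(x)|$.

The locus $|f|^{e_x}=|g|$ is open in $X'$, and its image in $X_C$ is open. On this image, $gs^{e_x}$ generates $(\lambda^+)^{\otimes e_x}$. By quasicompactness, some power $(\lambda^+)^{\otimes e}$ comes from an invertible $\cO^+$-submodule of $\lambda^{\otimes e}$ on the adic space $X_C$.

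The ringed space $(X_C,\cO^+)$ is the inverse limit of the admissible blow-ups of a projective model \cite[Theorem 2.22]{Sch1}. So this submodule descends to one of them. A finite modification makes the special fiber reduced \cite{BLR}.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Intersection numbers are preserved by specialization, cf.\ \cite{Gu}. Hence
\begin{equation}\label{E:sum}
e^d(\lambda^d)=\sum_Y\big((\cL|_Y)^d\big),
\end{equation}
where $Y$ runs through the irreducible components of the special fiber of $\mathfrak{X}$. We show that each term is divisible by $e^dp^{d(n-4h+1)}$.

Fix $Y$, with function field $\kappa$. The model $\mathfrak{X}$ is smooth at the generic point of $Y$, so near that point it is \'etale over a formal torus. By topological invariance of the \'etale site, it is there the base change of a smooth formal $W(k)$-scheme. Thus the point $y\in X_C$ above the generic point of $Y$ has a completed residue field $H$ of the kind considered in subsection \ref{S:local}. The point $y$ lies on no divisor, so $y\in U_C$.

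Let $T$ be the stalk of $\T$ at $\Spa(F,\cO_F)\ra U_C$, and fix a basis of it. Since $H\supset C$, the group $G$ acts on $T$ through the geometric fundamental group, hence trivially modulo $p^n$. The fiber of $\Xi$ satisfies $\Xi/\xi\Xi=D_y\otimes_HF$, which has an invariant basis. So Theorem \ref{T:local} applies. By Proposition \ref{P:det} with $m=n-3h$, the resulting lattice $\Lambda$ gives a variety $Y'$ and a line bundle $\cN$.

Let $V$ be a valuation ring of $\kb$, and let $F^+\subset\cO_F$ be its preimage. Pull the $M_i$ back along $\Spa(F,F^+)\ra X_C$, and then extend scalars along $\Ainf(F^+)\ra W(V)$. This map sends $\xi$ to the nonzerodivisor $p$. By Lemma \ref{L:integral} we get a chain over $V$ with successive quotients $Q_i\otimes V$. For $V=\kb$ its last term is $\Lambda$. By Lemma \ref{L:saturated}, for any $V$ its last term is $\Lambda\cap W(V)^r$. Theorem \ref{T:BS} therefore gives isomorphisms
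\[\lambda^+\otimes V\simeq\det\big(W(V)^r/(\Lambda\cap W(V)^r)\big),\]
compatible with the inclusions $V\subset\kb$.

For $V=\kb$ this isomorphism is $G$-equivariant. The module $W(\kb)^r/\Lambda$ is killed by $p^h$ and $n\geq h$, so $G$ acts on it only through the coefficients. Combining this with Proposition \ref{P:det} and Lemma \ref{L:model}, we obtain an isomorphism
\[\cL\otimes\kb\simeq\cN^{\otimes ep^{n-4h+1}}\otimes\kb\]
which is invariant under $\Aut(\kb/\kappa)$ and is an isomorphism over every $V$.

By invariance, it is defined over the perfection of $\kappa$, so some $p$-power of it is defined over $\kappa$. This power has no zero or pole at any valuation. It is therefore an isomorphism of line bundles on the normal variety $Y'$. Consequently
\[\big((\cL|_Y)^d\big)=\big((\cL|_{Y'})^d\big)=e^d\,p^{d(n-4h+1)}\,(\cN^d).\]
Together with \eqref{E:sum}, this proves the theorem. \qed

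\section{Application to families of complex varieties}

\subsection{Proof of Theorem \ref{T:geometric}}
The local monodromy is quasi-unipotent and congruent to $1$ modulo $p^n\geq3$, so it is unipotent. Descend $X$, $Z$ and $f$ to a finitely generated field, and embed that field in a finite extension $K$ of $\Q_p$. This changes neither $(\lambda^d)$ nor the geometric monodromy modulo $p^n$.

The local system $\T=R^wf_*\Z_p/\mathrm{torsion}$ is de Rham. Its filtered connection on $U$ is the Gauss--Manin connection with the Hodge filtration; see \cite[Theorem 8.8]{Sch2} and \cite[\S4.1]{DLLZ}. The logarithmic extension has nilpotent residues and locally free graded pieces \cite[\S3.2]{DLLZ}, so it is the canonical extension. Now apply Theorem \ref{T:main}. \qed

\begin{corollary}
In the situation of Theorem \ref{T:geometric}, let $X'\subset X$ be a subvariety of dimension $d'$ which meets $U$. Then $p^{d'(n-4h)}$ divides $(\lambda^{d'}\cdot X')$.
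\end{corollary}
\begin{proof}
Apply the theorem to a log resolution of $X'$. For unipotent local monodromy, the canonical extension and its filtration commute with pullback.
\end{proof}

\subsection{Proof of Corollary \ref{C:chern}}
Let $\lambda_w$ be the Griffiths line bundle in degree $w$. Every $H^w(Y)$ has Hodge level at most $e$, so $p^{n-4e}$ divides every $\deg\lambda_w$.

Let $x_1,\dots,x_e$ be the Chern roots of the relative tangent bundle $T_f$. As in \cite{BCOV}, we have
\[\mathrm{Td}(T_f)\sum_i(-1)^ii\,\mathrm{ch}(\Omega^i_{\cY/X})=-\sum_a\frac{x_a}{\exp(x_a)-1}\prod_{b\neq a}x_b.\]
The component of degree $e+1$ is $-c_1(T_f)c_e(T_f)/12$. By Grothendieck--Riemann--Roch,
\[\int_\cY c_1(T_f)c_e(T_f)=-12\sum_w(-1)^w\deg\lambda_w.\]
On the other hand $c(\cY)=c(T_f)(1+f^*c_1(X))$, which gives
\[c_1c_e(\cY)=\int_\cY c_1(T_f)c_e(T_f)+\deg c_1(X)\cdot\big(c_e(Y)+c_1c_{e-1}(Y)\big).\]
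The last term is $c_1c_e(X\times Y)$. The corollary follows. \qed

\subsection{Examples}\label{S:remarks}
Keep the hypotheses of Corollary \ref{C:chern}. If the fibers are arbitrary smooth projective surfaces, then $c_1c_2=24\chi(\cO)$ on threefolds, and we get
\[2\chi(\cY,\cO)\equiv2\chi(X,\cO)\,\chi(Y,\cO)\pmod{p^{n-8}}.\]
If the fibers are Calabi--Yau varieties of dimension $e$, then $c_1(T_f)$ is minus the pullback of $c_1(f_*\omega_{\cY/X})$, and we get
\[\chi_{\mathrm{top}}(Y)\cdot\deg f_*\omega_{\cY/X}\equiv0\pmod{12\,p^{\,n-4e}}.\]

\begin{remark}
Both algebraicity and characteristic zero are needed, already for $h=1$. For odd $p$ and large genus, the Hodge class is primitive on the level $p^n$ subgroup of the mapping class group \cite{Pu}. So there are differentiable surface bundles over surfaces with monodromy trivial modulo $p^n$ and signature $4$. In characteristic $\ell\neq p$, the families of abelian surfaces of Moret-Bailly \cite{MB} over $\mathbb{P}^1$ have trivial $p$-adic monodromy and a Hodge bundle of degree $\ell-1$.
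\end{remark}

\begin{remark}
The statement of Theorem \ref{T:geometric} makes sense for any polarized integral variation of Hodge structure. Simpson's conjecture that these come from geometry would predict a divisibility of this kind for all of them. The theorem thus gives a numerical test of that conjecture. We do not know a proof by complex geometry.
\end{remark}

\begin{thebibliography}{BCOV}
\bibitem[BC]{BC} L. Berger, P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
\bibitem[BCOV]{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).
\bibitem[BMS]{BMS} B. Bhatt, M. Morrow, P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).
\bibitem[BS]{BS} B. Bhatt, P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
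\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. 119 (1995).
\bibitem[Br]{Br} Y. Brunebarbe, \emph{Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures}, arXiv:2007.12965.
\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu, X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
\bibitem[Fa]{Fa} G. Faltings, \emph{A $p$-adic Simpson correspondence}, Adv. Math. 198 (2005).
\bibitem[FKW]{FKW} B. Farb, M. Kisin, J. Wolfson, \emph{The essential dimension of congruence covers}, Compos. Math. 157 (2021).
\bibitem[Gr]{Gr} P. Griffiths, \emph{Periods of integrals on algebraic manifolds III}, Publ. Math. IH\'ES 38 (1970).
\bibitem[GRT]{GRT} P. Griffiths, C. Robles, D. Toledo, \emph{Quotients of non-classical flag domains are not algebraic}, Algebr. Geom. 1 (2014).
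\bibitem[Gu]{Gu} W. Gubler, \emph{Local heights of subvarieties over non-archimedean fields}, J. Reine Angew. Math. 498 (1998).
\bibitem[HJ]{HJ} D. Hansen, C. Johansson, \emph{Perfectoid Shimura varieties and the Calegari--Emerton conjectures}, arXiv:2011.03951.
\bibitem[He]{He} T. He, \emph{Perfectoidness via Sen theory and applications to Shimura varieties}, arXiv:2407.14488.
\bibitem[HT]{HT} J.-M. Hwang, W.-K. To, \emph{Uniform boundedness of level structures on abelian varieties over complex function fields}, Math. Ann. 335 (2006).
\bibitem[Ka]{Ka} K. Kato, \emph{Heights of motives}, Proc. Japan Acad. Ser. A 90 (2014).
\bibitem[Li]{Li} D. Litt, \emph{Arithmetic representations of fundamental groups I}, Invent. Math. 214 (2018).
\bibitem[MB]{MB} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\mathbb{P}^1$}, Ast\'erisque 86 (1981).
\bibitem[Nad]{Nad} A. Nadel, \emph{The nonexistence of certain level structures on abelian varieties over complex function fields}, Ann. of Math. 129 (1989).
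\bibitem[Nat]{Nat} A. Nath, \emph{Canonical subgroups and perfectoid Shimura varieties}, arXiv:2612.42188.
\bibitem[Pa]{Pa} A. Partofard, \emph{Perfectoidness of proper Shimura varieties with limpid integral models}, arXiv:2609.33808.
\bibitem[Pu]{Pu} A. Putman, \emph{The Picard group of the moduli space of curves with level structures}, Duke Math. J. 161 (2012).
\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid spaces}, arXiv:2205.02016.
\bibitem[Sch1]{Sch1} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).
\bibitem[Sch2]{Sch2} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[Sch3]{Sch3} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Sh]{Sh} X. Shen, \emph{Perfectoid Shimura varieties of abelian type}, Int. Math. Res. Not. (2017).
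\bibitem[Zh]{Zh} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).
\end{thebibliography}

\end{document}
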